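# Derivation of the Extended Gross–Pitaevskii Equation for Quantum Droplets in a Two-Component Bose Gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive Petrov's time-dependent droplet equation, the Gross–Pitaevskii equation with the Lee–Huang–Yang nonlinearity, from the Schrödinger dynamics of a two-component Bose gas. The species attract each other, and the mixture is tuned to the threshold of mean-field collapse. The interactions are soft, with range shorter than the healing length by a power of the particle number. In this regime the zero-point energy of the Bogoliubov modes drives the condensate at leading order. On the torus we prove convergence with a polynomial rate for as long as the limiting solution is smooth and has no zeros. In $\mathbb R^3$ we identify the ground state energy and show that, for sufficiently strong attraction, low-energy states are self-bound droplets that keep their shape for all times.

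## 1. Background and Main Result

### 1.1. Setting

Two-component Gross–Pitaevskii (GP) theory predicts that a Bose mixture with scattering lengths $\mathfrak a_{11},\mathfrak a_{22}>0>\mathfrak a_{12}$ collapses once $\mathfrak a_{12}^2>\mathfrak a_{11}\mathfrak a_{22}$. Petrov [25] observed that, near this threshold, the Lee–Huang–Yang (LHY) energy is comparable to the residual mean-field energy and stops the collapse. The resulting quantum droplets have been observed [7, 27]. Their standard model is obtained by inserting the LHY energy of a homogeneous gas at equilibrium into the GP equation. Our purpose is to justify this model.

Let $\Omega$ be $\mathbb R^3$ or a torus $\mathbb T^3$ of any fixed side length. Take $N=N_1+N_2$ particles, with $N_1/N$ in a fixed compact subset of $(0,1)$. Put $\mathsf e_1=\sqrt{N_2/N_1}$ and $\mathsf e_2=-\sqrt{N_1/N_2}$, and give particle $j$ the "charge" $e_j=\mathsf e_\alpha$ if it belongs to species $\alpha$. Then
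$$\sum_je_j=0,\qquad \sum_je_j^2=N,\qquad e_j^2=1+(\mathsf e_1+\mathsf e_2)e_j. \tag{1.1}$$
We make one assumption on the interaction profile.

**(H)** The function $v$ is real, radial and supported in the unit ball, with $\int v=1$. For some integer $m\ge5$, it satisfies $\hat v(p)\ge c\langle p\rangle^{-2m}$ and $|\partial^\alpha\hat v(p)|\le C_\alpha\langle p\rangle^{-2m-|\alpha|}$ for all $\alpha$.

A nonnegative example is the normalized product of the kernel of $(1-\Delta)^{-m}$ with $\varphi*\varphi$, where $\varphi\geq 0$ is a radial bump function.

Fix $\kappa\in\mathbb R$ and $\gamma>0$. Write $\mathcal I[q]=(2\pi)^{-3}\int_{\mathbb R^3}q(p)\,dp$, and set
$$\epsilon=N^{-1/5},\quad M=N^\gamma,\quad v_M(z)=M^3v(Mz),\quad \mathsf v(p)=\hat v(p/M),\quad g=\kappa+\mathcal I\Big[\frac{\mathsf v^2}{2p^2}\Big].$$
The Hamiltonian, acting on $L^2_s(\Omega^{N_1})\otimes L^2_s(\Omega^{N_2})$, is
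$$H_N=-\sum_j\Delta_{x_j}+\sum_{i<j}\big(e_ie_j+g\epsilon^2e_i^2e_j^2\big)\,v_M\Big(\frac{x_i-x_j}{\epsilon}\Big). \tag{1.2}$$
For small $\gamma$, the Born series converges and gives the scattering lengths
$$8\pi\mathfrak a_{\alpha\beta}=N^{-3/5}\mathsf e_\alpha\mathsf e_\beta+\kappa N^{-1}\mathsf e_\alpha^2\mathsf e_\beta^2+O(M^2N^{-7/5}). \tag{1.3}$$
Thus $\kappa$ measures the distance from the threshold, and $\kappa<0$ is the side on which GP theory predicts collapse. The scattering lengths, the interparticle distance, the interaction range and the healing length of the charge density are ordered as
$$N^{-3/5}\ll N^{-1/3}\ll N^{-1/5-\gamma}\ll N^{-1/5}\ll1 .$$

### 1.2. The extended Gross–Pitaevskii equation

Define
$$F(\rho)=\frac\kappa2\rho^2+\frac{2\sqrt2}{15\pi^2}\rho^{5/2},\qquad \mathcal E(\phi)=\int_\Omega|\nabla\phi|^2+F(|\phi|^2).$$
By (1.3), at the densities $n_\alpha=N_\alpha\rho$, the quantity $NF(\rho)$ agrees to leading order with Petrov's energy density
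$$4\pi\sum_{\alpha,\beta}\mathfrak a_{\alpha\beta}n_\alpha n_\beta+\frac{512\sqrt\pi}{15}(\mathfrak a_{11}n_1+\mathfrak a_{22}n_2)^{5/2}.$$
Both species are expected to condense in one orbital, which should solve
$$i\partial_t\phi=-\Delta\phi+\kappa|\phi|^2\phi+\frac{\sqrt2}{3\pi^2}|\phi|^3\phi . \tag{1.4}$$

### 1.3. Main Result

For a normalized state $\Psi_N$, let $\Psi_{N,t}=e^{-itH_N}\Psi_N$. Let $\Gamma^{(\alpha)}_{N,t}$ be the one-particle density matrix of species $\alpha$, with trace one. We write $\mathbb E$ for expectation with respect to the squared modulus of the wave function, and $\mu_N=N^{-1}\sum_j\delta_{x_j}$ for the empirical measure.

There is $\gamma_0>0$, depending only on $m$, such that the following two theorems hold under (H) for every $0<\gamma\le\gamma_0$.

**Theorem 1.1.** *Let $\Omega=\mathbb T^3$ and $\kappa\in\mathbb R$. Let $\phi\in C^\infty([0,T]\times\Omega)$ be a nowhere vanishing solution of (1.4) with $\|\phi_0\|_2=1$. Suppose that*
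$$\delta_N:=\Big|\frac1N\langle\Psi_N,H_N\Psi_N\rangle-\mathcal E(\phi_0)\Big|+\sum_{\alpha}\big(1-\langle\phi_0,\Gamma^{(\alpha)}_{N,0}\phi_0\rangle\big)^{1/2}\le1 .$$
*Then, with $C$ independent of $N$ and $\Psi_N$,*
$$\sup_{0\le t\le T}\ \sum_\alpha\operatorname{Tr}\Big|\Gamma^{(\alpha)}_{N,t}-|\phi_t\rangle\langle\phi_t|\Big|\le C\big(\delta_N+N^{-\gamma}\big)^{1/2}. \tag{1.5}$$
*For every such $\phi$, there are initial states with $\delta_N\to0$ for which the left side of (1.5) is at most $CN^{-\gamma/2}$.*

**Theorem 1.2.** *Let $\Omega=\mathbb R^3$ and $\mathfrak e=\inf\{\mathcal E(\Phi):\|\Phi\|_2=1\}$.*

1. *For every $\kappa\in\mathbb R$, we have $N^{-1}\inf\operatorname{spec}H_N\to\mathfrak e$.*
2. *There is $\kappa_c<0$ such that $\mathfrak e<0$ if and only if $\kappa<\kappa_c$. In that case the set $\mathcal M$ of minimizers is nonempty. If moreover $N^{-1}\langle\Psi_N,H_N\Psi_N\rangle\to\mathfrak e$, then*
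$$\sup_{t\in\mathbb R}\ \mathbb E_{\Psi_{N,t}}\inf_{\Phi\in\mathcal M}d\big(\mu_N,|\Phi|^2\big)\longrightarrow0,$$
*where $d$ is the bounded Lipschitz distance.*

**Remarks.**

1. Theorem 1.1 assumes only condensation and convergence of the energy at time zero. No Bogoliubov structure is imposed on the initial state.
2. For $\kappa=0$, the whole nonlinearity comes from quantum fluctuations. This is the LHY fluid of [18].
3. Every smooth, nowhere vanishing $\phi_0$ generates a solution as in Theorem 1.1 for some $T>0$. The speed of charge waves degenerates at a zero of $\phi$, and we do not know whether the result survives the appearance of zeros.
4. The exponent $\gamma_0$ is small and we do not compute it. Potentials whose range is comparable to the scattering length are not covered.

### 1.4. Literature Overview

*Equilibrium.* Giuliani and Seiringer [15] proved the LHY formula for one species in a soft-potential regime like ours, and this regime was enlarged in [6]. For fixed repulsive potentials, see [29, 14, 1]. Repulsive mixtures are treated in [21, 24]. The closest precedent for Theorem 1.2 is Dyson's $N^{7/5}$ formula for the two-component Coulomb gas, proved by Lieb and Solovej [19] and Solovej [28]. There too the Bogoliubov energy enters at leading order. We use sliding localization, as in [12, 19], and our trial state follows [28].

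*Dynamics.* The GP equation was derived in [13], and quantitatively in [2]. The two-component system was derived by Olgiati [23]. Chong, Lee and Sun [10], whose paper is our starting point, obtained a rate that is uniform in time. These works concern repulsive interactions with scattering length of order $N^{-1}$, where the LHY term disappears in the limit. Fluctuations around the condensate are described in [17, 4, 8], in regimes where their effect on it is of lower order. To our knowledge, neither (1.4) nor its droplets have previously been derived from a many-body Hamiltonian.

*Method.* Modulated energies were applied to quantum many-body dynamics in [16, 9]; see also [11]. Our kinetic functional is an $N$-body version of the relative energy of quantum hydrodynamics [5]. We describe the Bogoliubov vacuum by a long-range Jastrow factor, as in [26].

The main difficulty is that the energy controls the stress only up to the *square root* of the excess energy, which is too weak for Grönwall's inequality. We remove this loss by averaging over the fast charge oscillations with a nonlinear virial identity (Lemma 4.4). For finite-dimensional classical systems, the corresponding idea is Bornemann's weak virial theorem [3].

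## 2. Estimates for the Bogoliubov Energy Density

### 2.1. Preliminaries

Throughout, $N$ is large. Constants $C,c>0$ are independent of $N$ and may depend on the fixed data. We use an auxiliary parameter $\eta=M^{-K}$. In the expressions $M^C$ and $\eta^{-C}$, the exponent depends only on $m$, and only finitely many exponents occur. We choose first $K$ and then $\gamma_0$ so that
$$M^C\eta^{1/2}\le M^{-4},\qquad \epsilon^{1/2}\eta^{-C}\le M^{-4}$$
for all of them. By (H),
$$c\langle p\rangle^{-2m}\le\mathsf v\le C\langle p/M\rangle^{-2m},\quad |p||\nabla\mathsf v|\le C\mathsf v,\quad \mathcal I[\mathsf v]=v_M(0)\le CM^3,\quad 1\le g\le CM. \tag{2.1}$$

### 2.2. Energy density and pressure

For $r\ge0$, put
$$E_r=\sqrt{p^4+2rp^2\mathsf v},\qquad F_M(r)=\frac g2r^2+\frac12\mathcal I[E_r-p^2-r\mathsf v].$$
The pressures are $\Pi_M=rF_M'-F_M$ and $\Pi=rF'-F$. For any function $G$, write $G(r|\rho)=G(r)-G(\rho)-G'(\rho)(r-\rho)$. For a symmetric matrix $B$, put
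$$\beta_B=\frac{p\cdot Bp}{p^2},\qquad q_B=(\operatorname{tr}B)\,\mathsf v+Bp\cdot\nabla\mathsf v .$$

**Lemma 2.1.**

1. *For $j=0,1,2$, we have $|F_M^{(j)}-F^{(j)}|\le Cr^{3-j}/M$. Also $-|\kappa|\le F_M''\le CM$ and $F_M\ge-Cr$.*
2. *For $r\geq 0$ and $\rho$ in a compact subset of $(0,\infty)$,*
$$|\Pi_M(r|\rho)|\le5F_M(r|\rho)+C(\sqrt r-\sqrt\rho)^2 .$$
3. *We have*
$$(\operatorname{tr}B)\,\Pi_M(r)=\frac g2(\operatorname{tr}B)r^2+\mathcal I[\beta_B(E_r-p^2)]+r\,\mathcal I\Big[\big(\tfrac12q_B-\beta_B\mathsf v\big)\frac{p^2}{E_r}\Big].$$

*Proof.* We have $F_M(0)=F_M'(0)=0$ and $F_M''=\kappa+f_M$, where
$$f_M(r)=\frac12\mathcal I\Big[\frac{\mathsf v^2}{p^2}\Big(1-(1+2r\mathsf v/p^2)^{-3/2}\Big)\Big].$$
Replacing $\mathsf v$ by $1$ gives $\sqrt{2r}/(2\pi^2)=F''-\kappa$. This replacement changes the integrand by at most $Crp^{-4}\min(1,p^2/M^2)$, whose integral is at most $Cr/M$.

The function $f_M$ is increasing and concave, with $0\le f_M\le CM$. Choose $r_*$, independent of $M$, with $f_M(r_*)\ge2|\kappa|$. Then $F_M''\ge-|\kappa|1_{r\le r_*}$, and part 1 follows.

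Since $0\le rf_M'\le f_M$,
$$|\Pi_M''|\le|\kappa|+2f_M\le5F_M''+6|\kappa|1_{r\le r_*}.$$
The second derivative of $(\sqrt r-\sqrt\rho)^2$ is at least $c1_{r\le r_*}$. Taylor's formula gives part 2.

For part 3, angular averaging replaces $B$ by $\frac13\operatorname{tr}B$. The identity $\mathcal I[\operatorname{div}(p(E_r-p^2))]=0$ reads
$$r\,\mathcal I[(p\cdot\nabla\mathsf v)p^2/E_r]=2r\,\mathcal I[\mathsf vp^2/E_r]-5\,\mathcal I[E_r-p^2].$$
The right side of part 3 is therefore $\operatorname{tr}B$ times $\frac g2r^2+\frac12\mathcal I[r\mathsf vp^2/E_r-E_r+p^2]$, which is $\Pi_M(r)$. ∎

### 2.3. An interpolation inequality

The next lemma compensates for the lack of convexity of $F$ when $\kappa<0$.

**Lemma 2.2.** *Let $\rho=|\phi_t|^2$, with $\phi$ as in Theorem 1.1. For $\delta,R>0$ there is $C$, independent of $t$, such that every $f\in H^1(\mathbb T^3)$ with $f\ge-1$ and $\|f\|_2\le R$ satisfies*
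$$\|f\|_2^2\le\delta\|\nabla f\|_2^2+C\|\rho f(2+f)\|^2_{H^{-4}}.$$

*Proof.* Suppose that $f_n$ violates the inequality with $C=n$ at time $t_n$. Then $f_n/\|f_n\|_2$ is bounded in $H^1$. Along a subsequence it converges in $L^2$ to a unit vector $h$, while $\|f_n\|_2\to b$ and $t_n$ converges. In the limit, $\rho h(2+bh)=0$. Since $2+bh\ge1$, this forces $h=0$, a contradiction. ∎

## 3. Dynamics of the Relative Energy

In this section and the next, $\Psi$ is normalized and $\langle\Psi,H_N\Psi\rangle\le CN$. On the torus, put
$$\rho=|\phi|^2,\qquad \mathbf a=\frac{\nabla\phi}{\phi}=\mathbf o+\frac i2\mathbf u,\qquad \mathbf D_j=\nabla_{x_j}-\mathbf a(x_j),$$
with $\mathbf o$ and $\mathbf u$ real. Then $\partial_t\rho+\operatorname{div}(\rho\mathbf u)=0$, and $B=\nabla\mathbf u$ is symmetric. On $\mathbb R^3$ we set $\mathbf a=0$.

### 3.1. Cell formalism

We rescale unitarily to the variables $z_j=x_j/\epsilon$. Gradients in configuration space, written $\nabla=(\nabla_j)_j$, refer to these variables. Introduce the measures
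$$s=\epsilon\sum_je_j\delta_{z_j},\qquad\mu=\epsilon^2\sum_je_j^2\delta_{z_j}.$$
Functions of $p$ act as Fourier multipliers in $z$. Then $H_N=\epsilon^{-2}(-\Delta+\mathcal V)$, where
$$\mathcal V=\frac12\langle s,\mathsf vs\rangle+\frac g2\langle\mu,\mathsf v\mu\rangle-\frac12\mathcal I[\mathsf v]\Big(\int d\mu+g\epsilon^4\sum_je_j^4\Big). \tag{3.1}$$

Fix a real radial $\chi_0\in C_c^\infty(|z|<1)$ with $\|\chi_0\|_2=1$. Fix also $\psi_0\in C_c^\infty(|z|<3)$, with values in $[0,1]$ and equal to $1$ for $|z|\le2$. For $y\in\epsilon^{-1}\Omega$, the *cell* at $y$ is the ball $\mathbb B=\{|z-y|<3/\eta\}$, regarded as a subset of $\mathbb R^3$. Usually suppressing $y$, put
$$\chi=\eta^{3/2}\chi_0(\eta(\cdot-y)),\qquad\psi=\psi_0(\eta(\cdot-y)),\qquad s_y=\chi s,\qquad\varrho=\int\chi^2d\mu,$$
$$Q[q]=\langle s_y,qs_y\rangle,\qquad \widetilde Q[q]=\langle\chi(\mu-\varrho),\,q\,\chi(\mu-\varrho)\rangle .$$
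Here a constant is identified with that multiple of Lebesgue measure. Note that $\int\chi^2dy=1$. The smoothed particle density
$$r(\epsilon y)=\epsilon^2\sum_j\chi(z_j)^2$$
is the convolution of $\mu_N$ with a probability density supported in a ball of radius $\epsilon/\eta$.

We measure errors in a cell by
$$\sigma=\eta^{3/2}\big(\|\psi s\|_{H^{-m}}+\|\psi\mu\|_{H^{-m}}\big),\qquad\mathfrak m=\eta^3\mu(\mathbb B),\qquad\tau^2=\eta^3\sum_{z_j\in\mathbb B}|\nabla_j\Psi|^2,$$
$$\mathcal A_y=\int\tau^2+\mathbb E(\sigma^2+\mathfrak m+\mathfrak m^2).$$
By Plancherel, $\int(\sigma^2+\mathfrak m^2)\,dy\le C(\|s\|_{H^{-m}}^2+\|\mu\|_{H^{-m}}^2)$. Hence (2.1), (3.1) and the energy bound give
$$\epsilon^3\,\mathbb E\big(\|s\|_{H^{-m}}^2+\|\mu\|_{H^{-m}}^2\big)+\epsilon^3\int\mathcal A_y\,dy\le CM^3. \tag{3.2}$$

### 3.2. The excess energy

Let $\iota$ be a smooth radial cutoff with values in $[0,1]$. We take it equal to $1$ for $M^{-2}\le|p|\le M^3$ and supported in $\frac12M^{-2}\le|p|\le2M^3$, with $|\nabla\iota|\le CM^2$. A symbol is *admissible* if it is supported in the latter annulus and has $C^1$ norm at most $M^C$.

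For $\lambda\in\eta\mathbb N_0\cap[0,M^{10}]$, put
$$\tilde{\mathsf v}=\iota\mathsf v,\qquad\tilde E=\sqrt{p^4+2\lambda p^2\tilde{\mathsf v}},\qquad k=\frac{\tilde{\mathsf v}}{\tilde E+p^2}.$$
The symbol $k$ is admissible, and
$$p^2(k+\lambda k^2)=\tfrac12\tilde{\mathsf v},\qquad p^2(1+2\lambda k)=\tilde E. \tag{3.3}$$
For a real, odd, admissible vector symbol $a$, let $b_a=ia\,s_y$. This is a real vector field on $\mathbb R^3$. Define the following vectors in $\mathbb C^{3N}$:
$$\mathsf B_a=\big(\epsilon e_j\psi(z_j)b_a(z_j)\big)_j,\qquad\mathsf P\Psi=\big(\epsilon\chi(z_j)\mathbf D_j\Psi\big)_j,\qquad\mathsf D_\lambda\Psi=\mathsf P\Psi+\mathsf B_{pk}\Psi .$$
Without the cutoffs, $\mathsf D_\lambda$ would annihilate $\phi^{\otimes N}\exp(-\frac12\langle s,ks\rangle)$. This is the Jastrow form of the Bogoliubov vacuum at density $\lambda$.

We use $\mathsf D_\lambda$ only in cells whose density is close to $\lambda$. Let $\theta$ be smooth, with values in $[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Let $\varpi\ge0$ be smooth and supported in $[-1,1]$, with integer translates summing to $1$. Set $\nu=\|\psi(\mu-\varrho)\|_{H^{-4}}$ and $\Lambda=M^{2m+20}$, and define
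$$\omega_\lambda=\varpi\Big(\frac{\varrho-\lambda}\eta\Big)\theta\Big(\frac{\nu^2}{\eta^2}\Big),\qquad w_\lambda=\omega_\lambda\,\theta\Big(\frac{Q[\tilde{\mathsf v}]}\Lambda\Big),\qquad w=\sum_\lambda w_\lambda\le1 .$$
The *excess energy* is $\mathcal X=\epsilon^3\int\mathcal X_y\,dy$, where
$$\mathcal X_y=\int\Big(\sum_\lambda w_\lambda|\mathsf D_\lambda\Psi|^2+(1-w)|\mathsf P\Psi|^2\Big)+\frac12\mathbb E\Big(Q[\mathsf v-w\tilde{\mathsf v}]+g\widetilde Q[\mathsf v]\Big). \tag{3.4}$$
Every term in (3.4) is nonnegative. Finally, define the modulated energy and the stress:
$$\mathcal H=\frac1N\sum_j\|\mathbf D_j\Psi\|^2+\epsilon^3\,\mathbb E\mathcal V,$$
$$\mathcal S=\frac2N\sum_j\langle\mathbf D_j\Psi,B(x_j)\mathbf D_j\Psi\rangle-\epsilon^3\,\mathbb E\sum_j\mathbf u(x_j)\cdot\nabla_{x_j}\mathcal V .$$
The next two propositions are proved in Section 4.

**Proposition 3.1.** *On $\mathbb T^3$ and on $\mathbb R^3$, the following hold.*

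1. $\big|\mathcal H-\mathcal X-\mathbb E\int F_M(r)\big|\le C/M$.
2. $\mathbb E\int\big|\nabla\sqrt{r+\eta}-\mathbf o\sqrt{r+\eta}\big|^2\le\mathcal X+C/M$.
3. *There are real functions $U_j$ of the configuration, with $|U_j|\le1/M$, such that $\Psi_j=e^{U_j}\Psi$ satisfies*
$$\frac1N\sum_j\|\mathbf D_j\Psi_j\|^2\le C(\mathcal X+1/M).$$

**Proposition 3.2.** *On $\mathbb T^3$, along the Schrödinger flow and for $0\le t\le T$,*
$$\Big|\int_0^t\Big(\mathcal S-\mathbb E\int(\operatorname{div}\mathbf u)\,\Pi_M(r)\Big)dt'\Big|\le C\int_0^t\mathcal X\,dt'+\frac CM .$$

### 3.3. Growth of the relative energy

Let $\Omega=\mathbb T^3$ and $\rho_N=\mathbb E\mu_N$. Let $\mathsf q_j=1-|\phi\rangle\langle\phi|$ act on $x_j$. Define
$$\mathcal R=\mathcal H-\int F'(\rho)\rho_N+\int\Pi(\rho),\qquad\mathcal W=\mathbb E\|\mu_N-\rho\|^2_{H^{-4}(\Omega)},\qquad\mathfrak d=\frac1N\sum_j\|\mathsf q_j\Psi\|^2 .$$

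**Proposition 3.3.** *For a suitable constant $C_1$, the functional $\mathcal F=\mathcal R+C_1(\mathcal W+1/M)$ satisfies*
$$\mathcal X+\mathcal W+\mathfrak d+\mathbb E\int|\Pi_M(r|\rho)|+\frac1M\le C\mathcal F . \tag{3.5}$$
*Along the Schrödinger flow, $\mathcal F(t)\le C\mathcal F(0)$ for $0\le t\le T$.*

*Proof.* Against a fixed smooth function, $\rho_N$ and $\mathbb Er$ differ by $O(\epsilon/\eta)$. Proposition 3.1(1) and Lemma 2.1(1) therefore give
$$\mathcal R=\mathcal X+\mathbb E\int F_M(r|\rho)+O(1/M).$$
Apply Lemma 2.2 to $f=\sqrt{(r+\eta)/\rho}-1$ and use Proposition 3.1(2). For every $\delta>0$ this gives
$$\mathbb E\|\sqrt r-\sqrt\rho\|_2^2\le\delta\mathcal X+C_\delta(\mathcal W+1/M).$$
With Lemma 2.1(2), we obtain (3.5) except for the term $\mathfrak d$. The Poincaré inequality with weight $\rho$ gives $\|\mathsf q_j\Psi_j\|\le C\|\mathbf D_j\Psi_j\|$. Since $\|\Psi_j-\Psi\|\le C/M$, Proposition 3.1(3) bounds $\mathfrak d$ as well.

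We turn to the time derivatives. Here and in Section 4.4 we compute with $H^4$ data. The time-integrated identities extend to $H^1$ data by density.

Write $\Psi=\phi^{\otimes N}f$ and $\mathcal U=\epsilon^{-2}\mathcal V-\sum_jF'(\rho(x_j))$. Then
$$i\Big(\partial_t+\sum_j\mathbf u(x_j)\cdot\nabla_{x_j}\Big)f=\mathcal Kf,$$
where $\mathcal K$ is the operator on $L^2(\rho^{\otimes N})$ with quadratic form $\int\rho^{\otimes N}(|\nabla_xf|^2+\mathcal U|f|^2)$. This form equals $N(\mathcal R-\int\Pi(\rho))$.

In the Lagrangian coordinates of $\mathbf u$, the measure $\rho^{\otimes N}$ is constant in time. So only the time dependence of the metric and of $\mathcal U$ contributes to the derivative of the form. Using $(\partial_t+\mathbf u\cdot\nabla)F'(\rho)=-(\operatorname{div}\mathbf u)\Pi'(\rho)$, we find
$$\dot{\mathcal R}=-\mathcal S+\int(\operatorname{div}\mathbf u)\big(\Pi(\rho)+\Pi'(\rho)(\rho_N-\rho)\big).$$
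By Proposition 3.2 and Lemma 2.1(1),
$$\mathcal R(t)\le\mathcal R(0)+C\int_0^t\Big(\mathcal X+\mathbb E\int|\Pi_M(r|\rho)|\Big)dt'+\frac CM. \tag{3.6}$$

Next, put $\varphi=(1-\Delta)^{-4}(\mu_N-\rho)$. The continuity equations for $|\Psi|^2$ and $\rho$ give
$$\dot{\mathcal W}=2\,\mathbb E\int\mathbf u\cdot\nabla\varphi\,d(\mu_N-\rho)+\frac4N\sum_j\operatorname{Im}\langle\nabla\varphi(x_j)\Psi,\mathbf D_j\Psi\rangle .$$
The first term is at most $C\mathcal W$, by the $H^4$ energy estimate for $\mathbf u\cdot\nabla$. For the second, use $\|\nabla\varphi\|_\infty\le C\|\varphi\|_{H^4}$ and
$$\operatorname{Im}\big(\overline\Psi\,\mathbf D_j\Psi\big)=e^{-2U_j}\operatorname{Im}\big(\overline{\Psi_j}\,\mathbf D_j\Psi_j\big). \tag{3.7}$$
We obtain $\dot{\mathcal W}\le C(\mathcal W+\mathcal X+1/M)$. Together with (3.5) and (3.6), this gives $\mathcal F(t)\le C\mathcal F(0)+C\int_0^t\mathcal F$. Grönwall's inequality concludes the proof. ∎

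### 3.4. Proof of the main theorems

*Proof of Theorem 1.1.* Put $\mathcal J=N^{-1}\sum_j\operatorname{Im}\langle\mathbf u(x_j)\Psi,\mathbf D_j\Psi\rangle$. Expanding $\nabla_{x_j}=\mathbf D_j+\mathbf a(x_j)$ gives
$$\frac1N\langle\Psi,H_N\Psi\rangle=\mathcal H+\mathcal J+\int\big(|\mathbf a|^2-\operatorname{div}\mathbf o-2|\mathbf o|^2\big)\rho_N .$$
With $\rho$ in place of $\rho_N$, the last integral equals $\|\nabla\phi\|_2^2$. Thus, for a fixed smooth function $G$,
$$\mathcal R=\frac1N\langle\Psi,H_N\Psi\rangle-\mathcal E(\phi)-\mathcal J+\int G(\rho_N-\rho). \tag{3.8}$$
By (3.7), $|\mathcal J|\le C\sqrt{1+\mathcal X}$. Also $\mathcal X\le\mathcal H+C$, because $F_M\ge-Cr$. It follows that $\mathcal X\le C$.

Since $\mathbf D_j=\mathbf D_j\mathsf q_j$,
$$\langle\mathbf u\Psi_j,\mathbf D_j\Psi_j\rangle=\langle\mathbf u\,\mathsf q_j\Psi_j,\mathbf D_j\Psi_j\rangle+\langle\mathbf D_j^*\mathbf u(1-\mathsf q_j)\Psi_j,\mathsf q_j\Psi_j\rangle .$$
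The operator $\mathbf D_j^*\mathbf u(1-\mathsf q_j)$ is bounded, so $|\mathcal J|\le C(\sqrt{\mathfrak d}+1/M)$.

The one- and two-particle densities are within $C\sqrt{\mathfrak d}$ of $\rho$ and $\rho\otimes\rho$ in $L^1$. Since $(1-\Delta)^{-4}$ has a bounded kernel, $\mathcal W\le C(\sqrt{\mathfrak d}+1/N)$. Moreover, (3.8) gives
$$\Big|\mathcal R-\frac1N\langle\Psi,H_N\Psi\rangle+\mathcal E(\phi)\Big|\le C(\sqrt{\mathfrak d}+1/M). \tag{3.9}$$
Hence $\mathcal F(0)\le C(\delta_N+1/M)$. The trace norms in (1.5) are at most $C\sqrt{\mathfrak d(t)}$, so Proposition 3.3 proves (1.5).

For the last assertion, take the nonnegative state of Lemma A.1 with $\Phi=|\phi_0|$, and multiply it by $(\phi_0/|\phi_0|)^{\otimes N}$. This adds $\frac14\int|\mathbf u|^2\rho_N$ to the energy per particle. The resulting state has $\mathcal J=0$, $\mathcal W\le CM^{-2}$, and energy per particle at most $\mathcal E(\phi_0)+C/M$. By (3.8), $\mathcal F(0)\le C/M$. Proposition 3.3 gives the claimed rate, and (3.9) gives $\delta_N\to0$. ∎

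*Proof of Theorem 1.2.* Lemma A.1 and density give the upper bound in part 1. For the lower bound, note that $\mathfrak e\le0$. Note also that $\mathfrak e$ is the infimum over $\|\Phi\|_2\le1$, since any missing mass can be spread out at infinity.

Let $\mathcal E_M$ be $\mathcal E$ with $F_M$ in place of $F$. Consider the random function $\Phi=\sqrt{r+\eta}-\sqrt\eta$, which satisfies $0\le r-\Phi^2\le2\sqrt{\eta r}$. We have $F_M'\ge-|\kappa|r$, and $\mathbb E\int r^{3/2}\le CM^3$ by (3.2). Proposition 3.1 therefore yields
$$\frac1N\langle\Psi,H_N\Psi\rangle\ge\mathbb E\,\mathcal E_M(\Phi)-\frac CM. \tag{3.10}$$
If $\mathcal E_M(\Phi)\le1$, then $\|\nabla\Phi\|_2\le C$. In that case Lemma 2.1(1) and Sobolev's inequality give $|\mathcal E_M(\Phi)-\mathcal E(\Phi)|\le C/M$. Thus $\mathcal E_M(\Phi)\ge\mathfrak e-C/M$ for every configuration, which proves part 1.

As a function of $\kappa$, the infimum $\mathfrak e$ is finite, concave and nondecreasing, and it is negative for $\kappa\ll0$. It vanishes for $\kappa$ near $0$, by $r^2\le r^{5/3}+r^{5/2}$ and the Gagliardo–Nirenberg inequality. This defines $\kappa_c$.

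Suppose $\mathfrak e<0$, and let $\mathfrak e(b)$ be the infimum at mass $b$. The identity
$$\mathcal E\big(\Phi(b^{1/3}\cdot)\big)=b^{-1}\mathcal E(\Phi)-(b^{-1}-b^{-1/3})\|\nabla\Phi\|_2^2$$
shows that $\mathfrak e(b)>b\,\mathfrak e$ for $0<b<1$. So the strict subadditivity condition holds, and negativity of $\mathfrak e$ excludes vanishing. By concentration–compactness [20], every sequence with $\|\Phi_n\|_2\le1$ and $\mathcal E(\Phi_n)\to\mathfrak e$ has a subsequence that converges in $L^2$, after translations, to an element of $\mathcal M$.

Under the hypothesis of part 2, (3.10) and the pointwise lower bound imply that $\mathcal E(\Phi)\to\mathfrak e$ in probability. The convergence is uniform in $t$, because the energy is conserved. Hence the $L^2$ distance from $\Phi$ to $\mathcal M$ tends to zero in the same sense. Finally, $\|r-\Phi^2\|_1=1-\|\Phi\|_2^2$ and $d(\mu_N,r)\le\epsilon/\eta$. ∎

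## 4. Bounds on the Energy and the Stress

Fix a cell. We write $A\approx A'$ if $|A-A'|\le CM^{-4}\mathcal A_y$. By (3.2), such an error contributes $O(1/M)$ after applying $\epsilon^3\int dy$. For relations indexed by $\lambda$, the notation means that the sum of the errors over $\lambda$ obeys this bound. This is automatic below, because the errors are estimated pointwise on the supports of the $\omega_\lambda$, which have bounded overlap.

### 4.1. Estimates for the cutoffs

Let $f=f_0(\eta(\cdot-y))$ with $f_0\in C_c^\infty$ fixed. If $l\geq0$ and $|\nabla q|\le M^C\langle p\rangle^{-m-l}$, the mean value theorem in Fourier space gives
$$\|[f,q]\|_{H^{-m}\to H^l}\le M^C\eta . \tag{4.1}$$
We also have $\|(\partial^\alpha\chi)s\|_{H^{-m}}\le C\eta^{|\alpha|}\sigma$ and $\varrho\le C\min(\sigma,\mathfrak m)$.

By (1.1), $|\varrho-r|\le C\epsilon\sigma$. Lemma 2.1(1) then gives
$$\mathbb EF_M(\varrho)\approx\mathbb EF_M(r),\qquad\mathbb E\Pi_M(\varrho)\approx\mathbb E\Pi_M(r). \tag{4.2}$$

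**Lemma 4.1.**

1. $\mathbb E\,\varrho(1-w)\le CM^{-10}\mathcal A_y$.
2. $|\nabla\omega_\lambda|\le\epsilon\eta^{-C}\min(1,\sqrt{\mathfrak m})$ *and* $\|\nabla^2\omega_\lambda\|\le\epsilon^2\eta^{-C}$.
3. *On $\operatorname{supp}\omega_\lambda$, multiplication by $\psi^2(\mu-\lambda)$ maps $H^4$ to $H^{-4}$ with norm at most $C\eta$.*

*Proof.* (1) Write $\nu^2=\epsilon^4\sum_{i,j}e_i^2e_j^2\mathsf K(z_i,z_j)$, where
$$\mathsf K(z,z')=\big\langle\psi(z)\delta_z-\chi(z)^2\psi,\ \psi(z')\delta_{z'}-\chi(z')^2\psi\big\rangle_{H^{-4}}.$$
This kernel is bounded, is supported in $\mathbb B^2$, and satisfies $\int\mathsf K(z,z')\,dz=0$.

Split configuration space into the regions $\Omega_I$ in which $I$ is the set of particles in $\mathbb B$. On each region $\mathfrak m$ is constant. For $i\ne j$ in $I$, the $L^1$ Poincaré inequality in $z_i$ gives
$$\Big|\int_{\Omega_I}\mathsf K(z_i,z_j)|\Psi|^2\Big|\le C\eta^{-1}\int_{\Omega_I}|\Psi||\nabla_i\Psi| .$$
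If $\mathfrak m\le cM^{10}$, then $|I|\le\epsilon^{-2}\eta^{-C}$. Sum over $i,j$ and $I$, including the diagonal terms, and use $2\epsilon|\Psi||\nabla_i\Psi|\le\epsilon^2|\Psi|^2+|\nabla_i\Psi|^2$. This gives
$$\mathbb E\,\nu^21_{\mathfrak m\le cM^{10}}\le\epsilon\eta^{-C}\mathcal A_y .$$

Choose $c$ so that $\mathfrak m\le cM^{10}$ implies $\varrho\le M^{10}/2$. On this event, $\varrho(1-w)\le M^{10}(\nu^2/\eta^2+Q[\tilde{\mathsf v}]/\Lambda)$, and $Q[\tilde{\mathsf v}]\le CM^{2m}\sigma^2$. On its complement, $\varrho\le CM^{-10}\mathfrak m^2$. This proves part 1.

(2) On $\operatorname{supp}\omega_\lambda$, testing $\psi(\mu-\varrho)$ against a bump equal to $1$ on $\mathbb B$ gives $\int\psi\,d\mu\le\eta^{-C}\min(1,\mathfrak m)$. Also $|\nabla\psi|^2\le C\psi$, since $\psi\ge0$. Regard $\psi(\mu-\varrho)$ as an $H^{-4}$-valued function of the configuration. By Cauchy–Schwarz, its derivative in a unit direction is at most $\epsilon\eta^{-C}\min(1,\sqrt{\mathfrak m})$. Its second derivative is at most $\epsilon^2\eta^{-C}$. The same bounds hold for $\varrho$, and the chain rule gives the claim.

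(3) This follows from $\nu\le2\eta$, $|\varrho-\lambda|\le\eta$, and the fact that $H^4$ is an algebra. ∎

We record the consequences of part 3. They all hold on $\operatorname{supp}\omega_\lambda$. By (4.1), $\|(1-\psi^2)b_a\|_{H^4}\le M^C\eta\sigma$. Hence
$$\|\psi^2b_a\,\mu-\lambda b_a\|_{H^{-4}}\le M^C\eta\sigma,\qquad\mathsf B_a\cdot\mathsf B_{a'}=\lambda Q[a\cdot a']+O(M^C\eta\sigma^2). \tag{4.3}$$

For a sequence $\zeta=(\zeta_j)$ of scalars or vectors, put $\mathsf J\zeta=\epsilon\sum_je_j\psi(z_j)\zeta_j\delta_{z_j}$. Then $\mathsf B_a=\mathsf J^*b_a$, and $\mathsf J\mathsf J^*$ is multiplication by $\psi^2\mu$. So every multiplier $q$ with $|q|\le M^C1_{|p|\le2M^3}$ satisfies
$$\|q\mathsf J\|^2_{\ell^2\to L^2}\le\lambda\|q\|_\infty^2+M^C\eta . \tag{4.4}$$

For real, even, admissible $q$, we have $\frac12\nabla_jQ[q]=\epsilon e_j\nabla(\chi\,qs_y)(z_j)$. Writing $\chi\zeta=(\chi(z_j)\zeta_j)_j$, we get
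$$|\nabla Q[q]|\le M^C\eta^{3/2}\|qs_y\|_2,\qquad\big|\tfrac12\nabla Q[q]-\chi\mathsf B_{pq}\big|\le M^C\eta^{5/2}\|qs_y\|_2 . \tag{4.5}$$

We will also need to remove the cutoffs from momentum integrals. If $|\beta|\le C$ and $|q|\le C\mathsf v$ are independent of $\lambda$, then
$$\begin{aligned}\sum_\lambda\mathbb E\,w_\lambda\varrho\,\mathcal I[\beta p^2k]&\approx\tfrac12\mathbb E\,\mathcal I[\beta(E_\varrho-p^2)],\\ \sum_\lambda\mathbb E\,w_\lambda\varrho\,\mathcal I[\iota qp^2/\tilde E]&\approx\mathbb E\,\varrho\,\mathcal I[qp^2/E_\varrho].\end{aligned} \tag{4.6}$$
Indeed, after factoring out $\varrho$, all integrands are bounded by $C\mathsf v$. The region $\iota\ne1$ contributes at most $CM^{-6}\varrho$. Elsewhere, replacing $\lambda$ by $\varrho$ costs $M^C\eta\varrho$. Removing $w$ costs $CM^3\varrho(1-w)$, which Lemma 4.1(1) controls.

### 4.2. Estimates for the kinetic terms

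**Lemma 4.2.** *Let $f$ be a real $C^1$ function supported in $\operatorname{supp}\omega_\lambda$, with $|f|\le M^C$ and $|\nabla f|\le M^C(\sigma+\sqrt{\mathfrak m})$. Then*
$$2\operatorname{Re}\int f\,\overline\Psi\,\mathsf B_a\cdot\mathsf P\Psi\approx\mathbb E\,f\big(Q[p\cdot a]-\varrho\,\mathcal I[p\cdot a]\big).$$
*The same holds with $\chi\nabla\Psi$ in place of $\mathsf P\Psi$.*

*Proof.* The two left sides differ by $2\epsilon\,\mathbb Ef\langle s_y,\mathbf o(\epsilon\cdot)\cdot b_a\rangle\approx0$. With $Z=\chi\mathsf B_a$, the second one equals $-\mathbb E(f\operatorname{div}Z+Z\cdot\nabla f)$. The term $Z\cdot\nabla f$ is negligible, because $|Z|\le M^C\eta^{3/2}\sigma$.

The kernel of $ia$ is odd, so particle $j$ does not contribute to $b_a(z_j)$. The divergence of this kernel at the origin is $-\mathcal I[p\cdot a]$. Subtracting the diagonal terms therefore gives
$$\operatorname{div}Z=\langle s,\operatorname{div}(\chi b_a)\rangle+\varrho\,\mathcal I[p\cdot a]=-Q[p\cdot a]+\varrho\,\mathcal I[p\cdot a]+O(M^C\eta\sigma^2).\qquad∎$$

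**Lemma 4.3.** *Let $\mathsf T$ be a real symmetric $3N\times3N$ matrix, which may depend on the configuration. Suppose that on $\operatorname{supp}\omega_\lambda$ we have $\mathsf T\mathsf B_{pk}=\mathsf B_a+O(M^C\eta\sigma)$, where $p\cdot a=\beta p^2k$. Then*
$$\int w_\lambda\overline{\mathsf P\Psi}\cdot\mathsf T\mathsf P\Psi\approx\int w_\lambda\overline{\mathsf D_\lambda\Psi}\cdot\mathsf T\mathsf D_\lambda\Psi-\mathbb E\,w_\lambda\Big(\frac12Q[\beta\tilde{\mathsf v}]-\varrho\,\mathcal I[\beta p^2k]\Big).$$

*Proof.* The first integral minus the second equals
$$-2\operatorname{Re}\int w_\lambda\overline\Psi\,(\mathsf T\mathsf B_{pk})\cdot\mathsf P\Psi-\mathbb E\,w_\lambda\mathsf B_{pk}\cdot\mathsf T\mathsf B_{pk}.$$
We may replace $\mathsf T\mathsf B_{pk}$ by $\mathsf B_a$, since $|\mathsf P\Psi|^2\le C(\tau^2+\mathfrak m|\Psi|^2)$. Lemma 4.2 applies with $f=w_\lambda$, by Lemma 4.1(2) and (4.5). Together with (4.3), it produces the stated constant and the form $-Q[\beta p^2(k+\lambda k^2)]$. Now use (3.3). ∎

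### 4.3. Proof of Proposition 3.1

*Part 1.* Let $q$ be $\mathsf v$ or $q_B$, with $B$ a bounded constant matrix. Its kernel is supported in the unit ball. So (4.1) gives
$$\begin{aligned}\langle\chi^2s,qs\rangle&=Q[q]+O(M^C\eta\sigma^2),\\ \langle\chi^2\mu,q\mu\rangle&=\widetilde Q[q]+q(0)\varrho^2+O(M^C\eta\sigma^2).\end{aligned} \tag{4.7}$$
In the second line we also used $\|(q-q(0))\chi\|_{H^m}\le M^C\eta$ and $\langle\chi(\mu-\varrho),\chi\rangle=0$.

Insert $1=\int\chi^2dy$ in (3.1). Up to $O(1/M)$, we find that $\mathcal H$ is $\epsilon^3\int dy$ of
$$\int|\mathsf P\Psi|^2+\frac12\mathbb E\Big(Q[\mathsf v]-\varrho\,\mathcal I[\mathsf v]+g\widetilde Q[\mathsf v]+g\varrho^2\Big).$$
By Lemma 4.3 with $\mathsf T=1$ and by (4.6), this is $\approx\mathcal X_y+\mathbb EF_M(\varrho)$. Now apply (4.2). In particular, $\mathcal X\le CM^3$.

*Part 2.* Define the random vectors
$$\mathsf g=-\sum_j\big(\epsilon\nabla\chi^2(z_j)+2\epsilon^2\chi(z_j)^2\mathbf o(x_j)\big),\qquad\mathsf z=\frac{\mathsf g}{2(r+\eta)},\qquad Z_j=\epsilon\chi(z_j)\mathsf z .$$
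At $x=\epsilon y$ we have $\mathsf g=\nabla_xr-2\mathbf or+O(\epsilon r/\eta)$. Also $|Z|^2=r|\mathsf z|^2$. Because $pk$ is odd,
$$Z\cdot\mathsf B_{pk}=\epsilon\,\mathsf z\cdot\langle s_y,b_{pk}\rangle=0 .$$
Thus $Z\cdot\mathsf P\Psi=Z\cdot\mathsf D_\lambda\Psi$ for every $\lambda$. By (3.4) and integration by parts,
$$\mathcal X_y\ge2\operatorname{Re}\int\overline\Psi\,Z\cdot\mathsf P\Psi-\mathbb E|Z|^2=\mathbb E\Big(\mathsf g\cdot\mathsf z-r|\mathsf z|^2-\epsilon\sum_j\chi(z_j)^2\operatorname{div}_j\mathsf z\Big).$$
We have $|\nabla_j\mathsf g|\le C\epsilon\eta^5$, $|\nabla_jr|\le C\epsilon^2\eta^4$ and $|\mathsf g|\le C\eta\mathfrak m/\epsilon$. So the last term is $O(\eta^4\mathfrak m)$, and
$$\mathbb E\frac{|\mathsf g|^2}{4(r+\eta)}\le\mathcal X_y+C\eta^4\mathcal A_y .$$
On $\mathbb R^3$, integration in $y$ gives the claim. On the torus, $\mathsf g/(2\sqrt{r+\eta})$ differs from the field in part 2 by $O(\sqrt\eta)$ in $L^2$. This difference is negligible because $\mathcal X\le CM^3$.

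*Part 3.* Since $\int\chi^2dy=1$, Cauchy–Schwarz in $y$ and convexity give
$$\sum_j\Big\|\epsilon\mathbf D_j\Psi+\epsilon e_j\Psi\int\sum_\lambda w_\lambda\big(\chi\nabla ks_y\big)(z_j)\,dy\Big\|^2\le\int\mathcal X_y\,dy. \tag{4.8}$$
Put
$$U_j=\epsilon e_j\int\sum_\lambda w_\lambda\,(\chi\,ks_y)(z_j)\,dy .$$
On $\operatorname{supp}w_\lambda$ we have $Q[\tilde{\mathsf v}]\le2\Lambda$. Hence $\|ks_y\|_\infty\le M^C$ and $|\nabla_jw_\lambda|\le\epsilon\eta^{-C}$ there. In particular $|U_j|\le\epsilon\eta^{-C}\le1/M$.

The gradient $\nabla_jU_j$ equals the field multiplying $\Psi$ in (4.8), plus
$$\epsilon e_j\int\sum_\lambda w_\lambda\,(\nabla\chi\;ks_y)(z_j)\,dy+O(\epsilon^2\eta^{-C}).$$
The last error comes from differentiating $w_\lambda$ and $s_y$. By Cauchy–Schwarz and Lemma 4.1(3), the squares of the first term sum over $j$ to at most $M^C\eta^2\int\sigma^2dy$. Multiply by $\epsilon^3$, take expectations, and use (3.2). ∎

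### 4.4. Time averages of the charge fluctuations

The next lemma says that, on time average, the charge structure factor takes its Bogoliubov value $\varrho p^2/E_\varrho$. The error is linear in the excess energy, with a constant independent of $M$.

**Lemma 4.4.** *Let $\Omega=\mathbb T^3$. Let $q(t,p)$ be real, even in $p$ and $C^1$ in $t$, with $|q|+|\partial_tq|\le C\mathsf v$ and $\iota q$ admissible. Along the Schrödinger flow, for $0\le t\le T$,*
$$\begin{aligned}\Big|\int_0^t\mathbb E\Big(Q[q]-\varrho\,\mathcal I\Big[\frac{qp^2}{E_\varrho}\Big]\Big)dt'\Big|\le{}&C\int_0^t\mathcal X_y\,dt'\\&+CM^{-4}\Big(1+\mathcal A_y(0)+\mathcal A_y(t)+\int_0^t\mathcal A_y\,dt'\Big).\end{aligned}$$

*Proof.* In this proof, $\approx$ allows errors $CM^{-4}(1+\mathcal A_y)$. By linearity we may assume $\mathsf v\le q\le C\mathsf v$.

**Step 1. The vector field.** Fix $\lambda$ and put $h=\iota q/\tilde E^2$. Then
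$$0\le h\le CM^8\tilde{\mathsf v},\qquad\lambda p^2h\le C,\qquad p^4h\le C\mathsf v,\qquad|\partial_th|\le Ch. \tag{4.9}$$
Let $\vartheta=\theta\big(Q[h]/(M^9\Lambda)\big)$, and let $\vartheta'$ be its derivative with respect to $Q[h]$. Then $|\vartheta'|Q[h]\le C$. By (4.9), $\vartheta=1$ wherever $w\ne0$, and $w=0$ wherever $\vartheta'\ne0$. Define
$$X=\tfrac12\,\omega_\lambda\vartheta\,\nabla Q[h].$$
This field involves only particles in $\mathbb B$. The virial identity for $i\epsilon^2\partial_t\Psi=(-\Delta+\mathcal V)\Psi$ reads
$$\epsilon^2\frac d{dt}\operatorname{Im}\langle\Psi,X\cdot\nabla\Psi\rangle-\epsilon^2\operatorname{Im}\langle\Psi,\partial_tX\cdot\nabla\Psi\rangle=\mathrm I+\mathrm{II}+\mathrm{III}, \tag{4.10}$$
where
$$\mathrm I=2\operatorname{Re}\langle\nabla\Psi,(\nabla X)\nabla\Psi\rangle,\qquad\mathrm{II}=\operatorname{Re}\langle\Psi\nabla\operatorname{div}X,\nabla\Psi\rangle,\qquad\mathrm{III}=-\mathbb E\,X\cdot\nabla\mathcal V .$$

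All pointwise bounds below are on $\operatorname{supp}(\omega_\lambda\vartheta)$. There $Q[h]\le M^C$, so $\|hs_y\|_{H^{m+6}}\le M^C$. By (4.5) and (4.9),
$$|\nabla Q[h]|+|X|+|\partial_tX|\le M^C\eta^{3/2}.$$
The time integral of the left side of (4.10), summed over $\lambda$, is therefore within the allowed error.

**Step 2. The term I.** Put $G=\chi\,hs_y$ and $\langle\cdot,\cdot\rangle_h=\langle\cdot,h\,\cdot\rangle$. The derivative of $s_y$ in a direction $\zeta$ is
$$\dot s=-\operatorname{div}\mathsf J(\chi\zeta)+\mathsf J(\nabla\chi\cdot\zeta).$$
In terms of $\dot s$,
$$\tfrac12\nabla Q[h]\cdot\zeta=\langle s_y,\dot s\rangle_h,\qquad\tfrac12\,\overline\zeta\cdot\nabla^2Q[h]\zeta=\|\dot s\|_h^2+\epsilon\sum_je_j\overline{\zeta_j}\cdot\nabla^2G(z_j)\zeta_j .$$
The last term is $O(\epsilon M^C|\zeta|^2)$. By (4.4), $\|\nabla^2Q[h]\|\le M^C\eta^3$.

Now take $\zeta=\nabla\Psi$. We have $\mathsf J(\chi\nabla\Psi-\mathsf P\Psi)=\epsilon\,\mathbf a(\epsilon\cdot)s_y\Psi$, so
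$$\|\dot s+\operatorname{div}\mathsf J\mathsf P\Psi\|_h\le M^C\eta(\tau+\sigma|\Psi|).$$
Let $\mathsf T=\mathsf J^*(h\,p\otimes p)\mathsf J$. By (4.4) and (4.9), $0\le\mathsf T\le C$. Derivatives of $\omega_\lambda$ are negligible by Lemma 4.1(2). Hence
$$\mathrm I\approx\int\omega_\lambda\Big(2\vartheta\,\overline{\mathsf P\Psi}\cdot\mathsf T\mathsf P\Psi+4\vartheta'\big|\langle s_y,\operatorname{div}\mathsf J\mathsf P\Psi\rangle_h\big|^2\Big). \tag{4.11}$$

**Step 3. The term II.** Taking the trace of the Hessian gives
$$\tfrac12\Delta Q[h]=\langle s,\Delta G\rangle+\int\big(\chi^2\mathcal I[p^2h]+|\nabla\chi|^2\mathcal I[h]\big)d\mu=-Y+R,$$
where
$$Y=Q[p^2h]-\varrho\,\mathcal I[p^2h],\qquad R=\big\langle s,(2\nabla\chi\cdot\nabla+\Delta\chi)hs_y\big\rangle+\mathcal I[h]\int|\nabla\chi|^2d\mu .$$
We have $|Y|\le M^C$ and $|R|\le M^C\eta(1+\sigma)$.

The first term of $R$ has the form $\langle s,Ls\rangle$. The function $(L+L^*)s$ is supported in $\operatorname{supp}\chi$ and has $H^5$ norm at most $M^C\eta^{5/2}\sigma$. Lemma 4.1(3) then gives $|\nabla R|\le M^C\eta^{5/2}(1+\sigma)$.

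Next,
$$\operatorname{div}X=\omega_\lambda\Big(\vartheta(R-Y)+\tfrac12\vartheta'|\nabla Q[h]|^2\Big)+\tfrac12\vartheta\,\nabla\omega_\lambda\cdot\nabla Q[h].$$
Differentiate once more, using the bounds above, Lemma 4.1(2) and (4.5). This gives
$$\nabla\operatorname{div}X=-2\omega_\lambda\,\chi\big(\vartheta\,\mathsf B_{p\,p^2h}+\vartheta'Y\,\mathsf B_{ph}\big)+O\big(M^C\eta^{5/2}(1+\sigma)\big).$$
In II the remainder is multiplied by $\eta^{-3/2}\tau|\Psi|$, so it is negligible. Apply Lemma 4.2 with $f=\omega_\lambda\vartheta$ and with $f=\omega_\lambda\vartheta'Y$:
$$\mathrm{II}\approx-\mathbb E\,\omega_\lambda\Big(\vartheta\big(Q[p^4h]-\varrho\,\mathcal I[p^4h]\big)+\vartheta'Y^2\Big). \tag{4.12}$$

**Step 4. The term III.** Since $\nabla v_M(0)=0$,
$$\nabla_j\mathcal V=\epsilon e_j(\nabla\mathsf vs)(z_j)+g\epsilon^2e_j^2(\nabla\mathsf v\mu)(z_j).$$
On $\operatorname{supp}\chi$ we may replace $s$ and $\mu$ by $\psi s$ and $\psi\mu$. Because $m\ge5$, the fields $\nabla\mathsf v\psi s$ and $\nabla\mathsf v\psi\mu$ have $H^4$ norm at most $M^C\eta^{-3/2}\sigma$.

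The second term of $\nabla_j\mathcal V$ contributes $O(\epsilon M^C\sigma)$ to $X\cdot\nabla\mathcal V$. The first contributes $\omega_\lambda\vartheta\int\nabla G\cdot\nabla\mathsf v\psi s\,d\mu$. Replace $\mu$ by $\lambda$ using Lemma 4.1(3), and commute $\chi$ through using (4.1). We obtain
$$\mathrm{III}\approx-\mathbb E\,\omega_\lambda\vartheta\,Q[\lambda p^2h\mathsf v]. \tag{4.13}$$

**Step 5. Cancellation.** Add (4.11)–(4.13), sum over $\lambda$, and write $\omega_\lambda\vartheta=w_\lambda+(\omega_\lambda\vartheta-w_\lambda)$. There are three kinds of terms.

The terms containing $\vartheta'$ are supported where $w=0$. By Cauchy–Schwarz and (4.9),
$$|\vartheta'|\big|\langle s_y,\operatorname{div}\mathsf J\mathsf P\Psi\rangle_h\big|^2\le C|\mathsf P\Psi|^2,$$
$$|\vartheta'|Y^2\le C|\vartheta'|\big(Q[h]\,Q[p^4h]+M^{22}\big)\le CQ[\mathsf v]+M^{-4}.$$
Their total is thus $O(\mathcal X_y+M^{-4})$.

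The weights $\omega_\lambda\vartheta-w_\lambda$ are nonnegative and sum to at most $1-w$. By (4.9), the terms carrying them are bounded by
$$C\int(1-w)\big(|\mathsf P\Psi|^2+(Q[\mathsf v]+M^3\varrho)|\Psi|^2\big)\le C\mathcal X_y+CM^{-4}\mathcal A_y .$$

It remains to treat the terms with weight $w_\lambda$. By (4.3), $\mathsf T\mathsf B_{pk}=\mathsf B_{\lambda p^2h\,pk}+O(M^C\eta\sigma)$. So Lemma 4.3 applies with $\beta=\lambda p^2h$, and the resulting terms in $\mathsf D_\lambda\Psi$ are $O(\mathcal X_y)$. Replacing $\mathsf v$ by $\tilde{\mathsf v}$ in (4.13) also costs $O(\mathcal X_y)$. What is left is
$$-\sum_\lambda\mathbb E\,w_\lambda\Big(Q\big[h(p^4+2\lambda p^2\tilde{\mathsf v})\big]-\varrho\,\mathcal I\big[p^4h(1+2\lambda k)\big]\Big).$$
By (3.3) and the definition of $h$, this equals
$$-\sum_\lambda\mathbb E\,w_\lambda\big(Q[\iota q]-\varrho\,\mathcal I[\iota qp^2/\tilde E]\big).$$
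Finally, $0\le\mathbb E\,Q[(1-w\iota)q]\le C\mathcal X_y$, and (4.6) removes the cutoffs from the last integral. Integrating (4.10) in time proves the lemma. ∎

### 4.5. Proof of Proposition 3.2

The interaction part of the stress involves
$$\sum_j\mathbf u(x_j)\cdot\nabla_{x_j}\mathcal V=\frac12\iint\frac{\mathbf u(\epsilon z)-\mathbf u(\epsilon z')}\epsilon\cdot\nabla v_M(z-z')\,\big(ds\,ds+g\,d\mu\,d\mu\big).$$
Write the quotient as $\int_0^1B(\epsilon z-\alpha\epsilon(z-z'))(z-z')\,d\alpha$, and expand $B=\sum_\ell B_\ell e^{i\ell\cdot x}$.

The kernel $B_\ell z\cdot\nabla v_M(z)$ has symbol $-q_{B_\ell}$. The factor $e^{-i\alpha\epsilon\ell\cdot(z-z')}$ translates this symbol, changing it by at most $\epsilon M^C\langle\ell\rangle^C|B_\ell|\langle p\rangle^{-2m}$. Since $B$ is smooth, (3.2) allows us to replace the quotient by $B(\epsilon z)(z-z')$. It also allows us to replace $B(\epsilon z)$ by $\int\chi(z)^2B(\epsilon y)\,dy$, both here and in the kinetic part, since the difference is $O(\epsilon/\eta)$ in $C^m$.

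By (4.7), up to $O(1/M)$, the stress $\mathcal S$ is therefore $\epsilon^3\int dy$ of
$$2\int\overline{\mathsf P\Psi}\cdot B\,\mathsf P\Psi+\frac12\mathbb E\Big(Q[q_B]+g\widetilde Q[q_B]+g(\operatorname{tr}B)\varrho^2\Big), \tag{4.14}$$
where $B=B(t,\epsilon y)$ acts on each component.

By (2.1), $|q_B|\le C\mathsf v$, so the term containing $\widetilde Q$ is $O(\mathcal X_y)$. Apply Lemma 4.3 with $\mathsf T=B$ and $\beta=\beta_B$, and then (4.6). This shows that
$$(4.14)\approx O(\mathcal X_y)+\mathbb E\Big(Q\big[\tfrac12q_B-\beta_B\mathsf v\big]+\mathcal I[\beta_B(E_\varrho-p^2)]+\frac g2(\operatorname{tr}B)\varrho^2\Big).$$
Integrate in time and apply Lemma 4.4 with $q=\frac12q_B-\beta_B\mathsf v$. By Lemma 2.1(3), the expectation becomes $(\operatorname{tr}B)\,\mathbb E\,\Pi_M(\varrho)$. Integration in $y$, together with (4.2) and (3.2), completes the proof. ∎

## Appendix A. Trial States

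**Lemma A.1.** *Let $0\le\Phi\in C_c^\infty(\Omega)$ with $\|\Phi\|_2=1$. There is a nonnegative normalized state $\Psi$ with*
$$\frac1N\langle\Psi,H_N\Psi\rangle\le\mathcal E(\Phi)+\frac CM .$$
*On the torus, $\Psi$ can be chosen so that also $\mathbb E\|\mu_N-\Phi^2\|^2_{H^{-4}}\le CM^{-2}$.*

*Proof.* We first work on the two-component Fock space, in the variables $z$, with all parameters of (1.2) fixed. Let $a_1,a_2$ be the annihilation fields of the two species. By (1.1), the fields
$$c=\sum_\alpha\sqrt{N_\alpha/N}\,a_\alpha,\qquad d=\sum_\alpha\sqrt{N_\alpha/N}\,\mathsf e_\alpha a_\alpha$$
are independent canonical fields. The charge density is $c^*d+d^*c+(\mathsf e_1+\mathsf e_2)d^*d$.

Define $\tilde E$ with $\lambda=\Phi(\epsilon y)^2$, and put
$$G_y=\frac14\Big(\frac{p^2}{\tilde E}+\frac{\tilde E}{p^2}-2\Big),\qquad A_y=\frac14\Big(\frac{p^2}{\tilde E}-\frac{\tilde E}{p^2}\Big),$$
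$$G=\int\chi G_y\chi\,dy,\qquad A=\int\chi A_y\chi\,dy .$$
The operators $G$ and $A$ are real and symmetric, and $G$ is trace class. Since $A_y^2=G_y(1+G_y)$ and $\int\chi^2dy=1$,
$$\begin{pmatrix}G&A\\A&1+G\end{pmatrix}\ge0 .$$
Every such pair is realized as $\langle d^*d\rangle=G$ and $\langle dd\rangle=A$ in a centered, possibly mixed, quasi-free state [22]. We take this state for $d$. For $c$ we take the coherent state with amplitude $\epsilon^{-1}(1-\epsilon^{3/2})^{1/2}\Phi(\epsilon z)$.

The operator norms and the kernels of $G$ and $A$ are bounded by $M^C$. The kernels are supported, in each variable, in a set of volume $C\epsilon^{-3}$. By Wick's rule, the contributions to the energy divided by $N$ are as follows, each up to $O(M^C\eta)$.

- The kinetic energy gives $\|\nabla\Phi\|_2^2+\epsilon^3\int\mathcal I[p^2G_y]\,dy$.
- The interaction proportional to $e_ie_j$ gives $\epsilon^3\int\lambda\,\mathcal I[\mathsf v(G_y+A_y)]\,dy$. Its terms cubic in $d$ vanish, and its quartic term is $O(\epsilon^2M^C)$.
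- The interaction proportional to $g$ gives $\frac g2\int\Phi^4$.

We have $G_y+A_y\le0$, $\mathsf v\ge\tilde{\mathsf v}$, and
$$p^2G_y+\lambda\tilde{\mathsf v}(G_y+A_y)=\tfrac12(\tilde E-p^2-\lambda\tilde{\mathsf v}).$$
Removing the cutoff $\iota$ costs $CM^{-6}$. By Lemma 2.1(1), the total is at most $\mathcal E(\Phi)+C/M$.

We now fix the particle numbers. By Wick's rule, the second quantization of a multiplication operator bounded by $1$ has variance at most $M^CN$. The number $\mathcal N_\alpha$ of particles of species $\alpha$ has mean $N_\alpha(1-\epsilon^{3/2})+O(N\epsilon^2M^C)$. So, with probability $1-O(\epsilon^2M^C)$,
$$0\le N_\alpha-\mathcal N_\alpha\le2N\epsilon^{3/2},\qquad\alpha=1,2. \tag{A.1}$$
On the torus, the same bounds applied to each Fourier mode give $\mathbb E\|\mu_N-\Phi^2\|^2_{H^{-4}}\le C\epsilon^3$.

Put $\mathcal L=H_N/N+M^5\|\mu_N-\Phi^2\|^2_{H^{-4}}$ on the torus, and $\mathcal L=H_N/N$ on $\mathbb R^3$. This operator preserves both particle numbers and is bounded below by $-CM^3(\mathcal N_1+\mathcal N_2)/N$. Hence some unit vector in a sector satisfying (A.1) has $\langle\mathcal L\rangle\le\mathcal E(\Phi)+C/M$.

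Add the missing particles, ignoring symmetry for the moment. On $\mathbb R^3$, place them in widely spread orbitals far from all other particles, at arbitrarily small cost. On the torus, place them in the constant orbital. The total charges of the old and of the new particles are both $O(N\epsilon^{3/2})$, and $\int v_M(x/\epsilon)\,dx=\epsilon^3$. So $\langle\mathcal L\rangle$ changes by $O(\epsilon M^C)$.

Finally, replace the wave function by the square root of the average of $|\Psi|^2$ over permutations within each species. This does not increase the kinetic energy, and it leaves the rest of $\langle\mathcal L\rangle$ unchanged. Both claims follow, since $H_N/N\ge-CM^3$. ∎
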